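\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}

\title{The Nash tower of an algebraic variety}
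\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that iterated Nash blow-ups desingularize an arbitrary algebraic variety along every arc that meets its smooth locus. This holds in characteristic zero, and in every characteristic if the blow-ups are normalized. It follows that Nash blow-ups uniformize all discrete valuations, of any rank, and that their smooth loci assemble into a functorial smooth model which satisfies the valuative criterion of properness for discrete valuation rings. We also show that this model need not be of finite type for a Grassmannian Schubert variety: the iterated Nash blow-ups of these varieties contain every toric singularity.
\end{abstract}

\maketitle

\section{Introduction}

The Nash blow-up replaces each singular point of a variety $X$ by the limiting positions of nearby tangent spaces. It involves no choices and leaves the smooth locus untouched. Repeating it, with or without normalization at each step, produces a sequence $X=X_0\leftarrow X_1\leftarrow X_2\leftarrow\cdots$ that we call the Nash tower. Semple \cite{Sem54}, and later Nash, asked whether the tower always reaches a smooth variety. In characteristic zero, the answer is yes for curves, by Nobile \cite{No75}, and for the normalized tower of a surface, by Spivakovsky \cite{Sp90}. Recently, Castillo, Duarte, Leyton-\'Alvarez, and Liendo \cite{CDLL26} showed that the answer is no in dimension four and higher. Their examples leave open what the tower does accomplish for a general variety.

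Our main result is that the question of Semple and Nash has a positive answer along every arc. If an arc on $X$ is not contained in the singular locus, then its lift to some $X_N$ lies entirely in the smooth locus. Moreover, $N$ depends only on $X$ and on the order of the Jacobian ideal along the arc (Theorem \ref{T:main}). There is no restriction on the dimension or the singularities of $X$, and for the normalized tower there is none on the characteristic. The theorem has the following consequences.
\begin{itemize}
\item The Nash tower gives local uniformization of every discrete valuation, of any rank.
\item The union $X_\infty$ of the smooth loci of the $X_n$ is a smooth scheme, locally of finite type, and $X_\infty\to X$ is a birational surjection satisfying the valuative criterion of properness for discrete valuation rings. It commutes with smooth morphisms and with products.
\item For a family over a curve with smooth generic fiber, finitely many Nash blow-ups give a N\'eron smoothening.
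\end{itemize}
Thus the only property of a resolution of singularities that $X_\infty$ can lack is quasi-compactness.

In \cite{Hi83}, Hironaka proves that Nash blow-ups uniformize divisorial valuations in characteristic zero. To our knowledge, this is the only earlier theorem of this kind for arbitrary varieties; see the survey \cite{Du26}. For toric varieties, Gonz\'alez P\'erez and Teissier \cite{GT14} treat monomial valuations of maximal rank, and Duarte \cite{Du14} treats a larger class of valuations on toric surfaces. The theorems of Nobile and Hironaka, and the characteristic zero case of the theorem of Gonz\'alez P\'erez and Teissier, are special cases of our results. We do not claim that the existence of some uniformizing model for a given arc is new. The point is that one canonical tower works for all arcs.

Our proof keeps Hironaka's idea of following the Jacobians between consecutive levels until they become units. For a divisorial valuation, their total order is bounded by comparison with a model on which the divisor appears. An arc has no such model. We instead use formal flows on $X$, which lift through the entire tower and supply the missing bound.

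In \cite{RSW20}, Richmond, Slofstra, and Woo use a group action to identify the Nash blow-up of a cominuscule Schubert variety with another Schubert variety, and they find that it is usually still singular. One might hope that the rest of the tower is equally tame, at least for Grassmannians. Our second result shows the opposite. Up to a smooth factor, every affine toric variety is an open subset of an iterated Nash blow-up of a Grassmannian Schubert variety (Theorem \ref{T:Schubert}). In particular, Nash blow-ups do not resolve all Grassmannian Schubert varieties.

Section \ref{S:arcs} sets up the Nash tower, states the main theorem, and derives its consequences. Section \ref{S:flows} develops formal flows and proves the theorem. Section \ref{S:Grass}, which is independent of Section \ref{S:flows}, treats Grassmannian Schubert varieties.

\section{Lifting arcs to Nash blow-ups}\label{S:arcs}

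Let $k$ be an algebraically closed field. A variety is an integral separated scheme of finite type over $k$. Let $X$ be a variety of dimension $d$ with function field $K$ and smooth locus $X^\reg$. The Grassmannian of rank $d$ quotients of $\Omega_X$ has a canonical section over $X^\reg$, and the {\bf Nash blow-up} of $X$ is the closure of its image. The projection to $X$ is proper and is an isomorphism over $X^\reg$.

\subsection{The Nash tower and its charts}

By the {\bf Nash tower} of $X$ we mean either of the following sequences $X=X_0\leftarrow X_1\leftarrow\cdots$.
\begin{enumerate}
\item The {\bf ordinary} tower: $k$ has characteristic zero, and $X_{n+1}$ is the Nash blow-up of $X_n$.
\item The {\bf normalized} tower: $k$ has any characteristic, and $X_{n+1}$ is the normalization of the Nash blow-up of $X_n$.
\end{enumerate}
All results of Sections \ref{S:arcs} and \ref{S:flows} apply to both. The restriction in (1) is necessary, since in positive characteristic the Nash blow-up of a singular curve can be an isomorphism \cite{No75}. We use the standard facts that Nash blow-ups and normalizations commute with products, with smooth morphisms, and with extensions of the algebraically closed field $k$.

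A {\bf coordinate system} is a tuple $b=(b_1,\ldots,b_d)$ in $K$ such that $db_1,\ldots,db_d$ is a basis of $\Omega_{K/k}$. Equivalently, $K$ is a finite separable extension of $k(b)$. We write $\partial/\partial b_i$ for the dual derivations. If $R\subseteq K$ is a $k$-subalgebra containing $b$, set
$$R[\partial_bR]:=R\left[\,\partial f/\partial b_i\mid f\in R,\ 1\leq i\leq d\,\right].$$
By the chain rule, it is enough to let $f$ run over generators of $R$, and the construction commutes with localization.

\begin{lemma}\label{L:charts}
Let $\Spec A\subseteq X$ be open. For each coordinate system $b$ in $A$, the scheme $\Spec A[\partial_bA]$ is an open subset of the Nash blow-up of $\Spec A$, and these open subsets cover it.
\end{lemma}

\begin{proof}
Choose generators $a_1,\ldots,a_r$ of $A$, which may be taken to include any given coordinate system. The Nash blow-up is the closure of the graph of the Gauss map to $\Gr(d,r)$. A standard chart of $\Gr(d,r)$ is indexed by a choice $b$ of $d$ generators. It meets the graph exactly when $b$ is a coordinate system, and then its coordinates pull back to the functions $\partial a_j/\partial b_i$.
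\end{proof}

\subsection{The Nash tower along an arc}

An {\bf arc} on $X$ is a $k$-morphism $\gamma:\Spec V\to X$, where $V$ is a discrete valuation ring containing $k$. The Jacobian ideal $\Jac_X$ is the $d$-th Fitting ideal of $\Omega_X$; its zero set is the singular locus. The {\bf order} of $\gamma$ is the valuation of the ideal $\Jac_X\cdot V$. It is finite exactly when $\gamma$ sends the generic point into $X^\reg$. In that case $\gamma$ lifts uniquely to each $X_n$, and the image of the closed point is the {\bf center} of $\gamma$ on $X_n$. Once the center is a smooth point, it remains so at all higher levels.

For example, suppose $\gamma$ runs along a torus-stable curve from a smooth point of a Schubert variety to a torus-fixed point. Its center on the Nash blow-up is then a Peterson translate in the sense of Carrell and Kuttler \cite{CK03}. Our main theorem says that taking such limits repeatedly, on any variety, leads to a smooth point.

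\begin{theorem}\label{T:main}
Let $X$ be a variety and let $e\geq 0$. There is an integer $N$ such that, for every arc on $X$ of order at most $e$, the center on $X_N$ is a smooth point. In particular, every arc that meets $X^\reg$ lifts into $X_n^\reg$ for all large $n$.
\end{theorem}

The proof is given in Section \ref{S:flows}. The number $N$ cannot be bounded in terms of $e$ and $d$ alone.

\begin{example}
Consider the ordinary tower of the surface $xy=z^r$, with $r\geq2$, and the arc $(x,y,z)=(t,0,0)$, which has order one. Using the coordinate system $(x,z)$ at each step, we obtain for $n\leq r-1$ a chart of $X_n$ with coordinate ring
$$k\left[\,x,\ z,\ z^{r-i}/x^{j+1}\mid i,j\geq0,\ i+j\leq n\,\right].$$
The center of the arc is the origin of this toric chart. If $n<r-1$, then $x$ and $z$ are indecomposable monomials that do not generate the ring, so the center is singular. If $n=r-1$, the ring is $k[x,z/x]$.
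\end{example}

A valuation is {\bf discrete of rank $r$} if its value group is $\Z^r$ with the lexicographic order.

\begin{corollary}\label{C:valuations}
Let $v$ be a discrete valuation of $K/k$, of any rank, that has a center on $X$. Then the center of $v$ on $X_n$ is a smooth point for all large $n$.
\end{corollary}

\begin{proof}
Let $V$ be the valuation ring, with primes $0=\mfp_0\subset\cdots\subset\mfp_r$. The morphism $\Spec V\to X$ lifts to every $X_n$ and sends $\mfp_0$ to the generic point. Suppose $\mfp_{i-1}$ maps into $X_n^\reg$. The discrete valuation ring $(V/\mfp_{i-1})_{\mfp_i}$ then defines an arc of finite order on $X_n$. By Theorem \ref{T:main} for $X_n$, the point $\mfp_i$ maps into the smooth locus at some higher level. The result follows by induction on $i$.
\end{proof}

Some hypothesis on $v$ is needed. The examples in \cite{CDLL26} have singular points $p_n\in X_n$ with $p_{n+1}$ lying over $p_n$ for all $n$, and a valuation ring dominating all of their local rings is never uniformized.

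The inverse of $X_{n+1}\to X_n$ over the smooth locus is an open immersion $X_n^\reg\to X_{n+1}^\reg$. Gluing along these maps, we define
$$X_\infty:=\bigcup_{n\geq0}X_n^\reg.$$
This is a smooth, integral, separated scheme, locally of finite type over $k$.

\begin{corollary}\label{C:limit}
The natural morphism $\pi:X_\infty\to X$ has the following properties.
\begin{enumerate}
\item It is surjective, and it is an isomorphism over $X^\reg$.
\item Let $V$ be a discrete valuation ring with a morphism $\Spec V\to X$. Every lift of its generic point to $X_\infty$ extends uniquely to a lift $\Spec V\to X_\infty$.
\item We have $(X\times X')_\infty=X_\infty\times X'_\infty$ for every variety $X'$, and $Y_\infty=Y\times_XX_\infty$ for every smooth morphism of varieties $Y\to X$.
\item It is quasi-compact if and only if some $X_n$ is smooth.
\end{enumerate}
\end{corollary}

\begin{proof}
In (2), the generic point lands in some $X_n^\reg$. Since $X_n\to X$ is proper, it extends to an arc of finite order on $X_n$. Theorem \ref{T:main} lifts this arc to $X_\infty$, and the lift is unique by separatedness. Every non-generic point of $X$ is the center of a discrete valuation ring of $K$, so (2) gives the surjectivity in (1). The rest of (1) holds at every finite level, as does (3). Finally, if $X_\infty$ is quasi-compact, then it equals some $X_n^\reg$. It also surjects onto $X_n$, by (1) applied to $X_n$, so $X_n$ is smooth. The converse is clear.
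\end{proof}

The uniformity in Theorem \ref{T:main} also yields statements about a single level of the tower.

\begin{corollary}\label{C:finite}
\hfill
\begin{enumerate}
\item If $X$ is projective and $D\geq1$, then there is an $N$ such that $X_N^\reg$ contains the strict transform of every integral curve of degree at most $D$ that meets $X^\reg$.
\item If $X\to C$ is a dominant morphism to a smooth curve with smooth generic fiber, then there is an $N$ such that every formal section $\Spec\widehat{\cO}_{C,c}\to X$, at any closed point $c$, lifts into the smooth locus of $X_N\to C$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), choose $\delta$ so that $\Jac_X(\delta)$ is globally generated. Every closed point of the normalization of such a curve gives an arc of order at most $\delta D$. For (2), the singular locus of $X$ lies in finitely many fibers. Some power of their ideal is contained in $\Jac_X$, and the exponent bounds the order of every formal section. A morphism from a smooth variety to $C$ is smooth at any point through which a formal section passes.
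\end{proof}

Part (2) says that $X_N$ is a smoothening in the sense of N\'eron \cite[Section 3.1]{BLR90}.

\section{Formal flows}\label{S:flows}

Let $s=(s_1,\ldots,s_d)$ be indeterminates. A {\bf formal flow} is a $k$-algebra homomorphism $\Phi:K\to K[[s]]$ with $\Phi(f)\equiv f$ modulo $(s)$ for all $f$. These are also known as multivariate Hasse--Schmidt derivations. A $k$-subalgebra $R\subseteq K$ is {\bf stable} under $\Phi$ if $\Phi(R)\subseteq R[[s]]$.

If $b$ is a coordinate system, then by Hensel's lemma there is a unique formal flow $\tau_b$ with $\tau_b(b_i)=b_i+s_i$. We call it the {\bf Taylor flow} of $b$. The coefficient of $s_i$ in $\tau_b(f)$ is $\partial f/\partial b_i$, and in characteristic zero $\tau_b(f)$ is given by Taylor's formula.

\subsection{Lifting flows through the tower}

We first rescale a Taylor flow so that it extends across the singular locus. The argument is the one used for Tougeron's implicit function theorem \cite{To72}; see \cite{Na12} for related results on integrable derivations.

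\begin{lemma}\label{L:flow}
Let $\Spec A\subseteq X$ be open, and let $\xi\in\Spec A$ be a smooth point, not necessarily closed. There are a coordinate system $x$ in $A$ and an element $h\in A$ with $h(\xi)\neq0$ such that $A$ is stable under the formal flow
$$\Phi(f):=\tau_x(f)(h^2s_1,\ldots,h^2s_d).$$
\end{lemma}

\begin{proof}
By the Jacobian criterion, we can choose generators $x_1,\ldots,x_d,y_1,\ldots,y_m$ of $A$ and polynomial relations $F=(F_1,\ldots,F_m)$ among them such that the matrix $J=(\partial F_i/\partial y_j)(x,y)$ has determinant $h$ with $h(\xi)\neq0$. Then $x$ is a coordinate system.

Let $J^*$ be the adjugate of $J$, and let $z=(z_1,\ldots,z_m)$ be indeterminates. Expanding gives
$$F(x+h^2s,\,y+hz)=hJz+h^2G(s,z)=hJ\bigl(z+J^*G(s,z)\bigr),$$
where the entries of $G$ lie in the ideal $(s)+(z)^2$ of $A[s,z]$. By successive approximation, the equation $z=-J^*G(s,z)$ has a solution $z(s)$ with entries in $(s)A[[s]]$. Now $y+hz(s)$ and $\Phi(y)$ both solve $F(x+h^2s,Y)=0$, and both are congruent to $y$ modulo $(s)$. Since $J$ is invertible over $K$, they are equal. Hence $\Phi$ sends every generator of $A$ into $A[[s]]$.
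\end{proof}

The next lemma shows that a flow on $X$ survives at every level of the tower. Part (3) is due to Seidenberg \cite{Sei66}.

\begin{lemma}\label{L:stable}
Let $R$ be a $k$-subalgebra with fraction field $K$ that is stable under a formal flow $\Phi$. Then the following rings are also stable:
\begin{enumerate}
\item every localization of $R$,
\item the ring $R[\partial_bR]$, for every coordinate system $b$ in $R$, and
\item the normalization $\overline R$, if $R$ is essentially of finite type over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because a power series is invertible whenever its constant term is.

For (2), let $R'=R[\partial_bR]$, and let $\partial_j=\partial/\partial b_j$ act on $K[[s]]$ coefficientwise. For all $f\in K$,
\begin{equation}\label{Eq:chain}
\partial_j\Phi(f)=\sum_{i=1}^d\Phi(\partial_if)\,\partial_j\Phi(b_i).
\end{equation}
Indeed, both sides are $k$-derivations from $K$ to $K[[s]]$, viewed as a $K$-module through $\Phi$, and they agree on $b_1,\ldots,b_d$. The matrix $(\partial_j\Phi(b_i))$ has entries in $R'[[s]]$ and is the identity modulo $(s)$, so it is invertible over $R'[[s]]$. If $f\in R$, the left side of \eqref{Eq:chain} lies in $R'[[s]]$. Therefore $\Phi(\partial_if)\in R'[[s]]$ for every $i$.

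For (3), the ring $\overline R$ is a Noetherian normal domain, and hence so is $\overline R[[s]]$. If $f\in\overline R$, then $\Phi(f)$ is a quotient of elements of $R[[s]]$ and is integral over $R[[s]]$. Thus $\Phi(f)\in\overline R[[s]]$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

We need a smoothness criterion for the union of the local rings along an arc. Recall that a variety whose Nash blow-up is an isomorphism is smooth, by Nobile \cite{No75} in characteristic zero and by Duarte and N\'u\~nez-Betancourt \cite{DN22} for normal varieties in positive characteristic. The following lemma is a version of these results in which finiteness is a conclusion instead of a hypothesis.

\begin{lemma}\label{L:smooth}
Let $R\subseteq K$ be a local $k$-subalgebra, not assumed Noetherian, with fraction field $K$ and residue field $k$. Suppose $R$ contains a coordinate system $b$ with $R[\partial_bR]=R$. If $k$ has positive characteristic, suppose also that $R$ is integrally closed. Then $R$ is a regular local ring, essentially of finite type over $k$.
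\end{lemma}

\begin{proof}
After subtracting constants, we may assume that each $b_i$ lies in the maximal ideal. Write $\partial_i=\partial/\partial b_i$.

We first show that $R$ is stable under $\tau_b$. In characteristic zero this follows from Taylor's formula. In characteristic $p$, the tuple $b$ is a $p$-basis of $K$. Thus any nonzero $f\in R$ can be written as $\sum_\alpha c_\alpha^pb^\alpha$, with $c_\alpha\in K$ and $0\leq\alpha_i<p$. If $\alpha$ has maximal total degree among the indices with $c_\alpha\neq0$, then $\alpha!\,c_\alpha^p=\partial^\alpha f\in R$. As $R$ is integrally closed, $c_\alpha\in R$. Subtracting this term and repeating shows that $R=R^p[b]$, and hence that $R=R^q[b]$ for every power $q$ of $p$. Since $\tau_b(c^q)\equiv c^q$ modulo $(s)^q$, all coefficients of $\tau_b(f)$ of degree less than $q$ lie in $R$. As $q$ is arbitrary, $R$ is stable.

Let $P=k[b]$ and $B=k[[s]]$, and let $\mfm_B$ be the maximal ideal of $B$. Reducing the coefficients of $\tau_b$ modulo the maximal ideal of $R$ gives a local homomorphism $\theta:R\to B$ with $\theta(b_i)=s_i$. The domain $R$ is algebraic over $P$, so each of its nonzero ideals contains a nonzero element of $P$. Therefore $\theta$ is injective, and we use it to regard $K$ as a subfield of $\Frac B$.

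Let $C$ be the integral closure of $P$ in $K$. It is finite over $P$, and $C\subseteq B$ because $B$ is normal. Let $S$ be the localization of $C$ at $C\cap\mfm_B$. This is the local ring of a closed point of a normal variety, so its completion $\widehat S$ is a domain of dimension $d$. The map $\widehat S\to B$ is surjective, and hence an isomorphism. Thus $S$ is regular, and by faithful flatness
$$S=K\cap B\supseteq R.$$
It remains to prove that $R=S$. If $R$ is integrally closed, then $C\subseteq R$, and $S\subseteq R$ because $\theta$ is local. This settles the case of positive characteristic.

Suppose $k$ has characteristic zero. It is enough to show that $B$ is flat over $R$, since then it is faithfully flat and $K\cap B=R$. Consider
$$Q:=R\otimes_PB,\qquad Q':=K\otimes_{k(b)}\Frac B.$$
Since $B$ is flat over $P$, the ring $Q$ is flat over $R$ and embeds in $Q'$. The ring $Q'$ is a finite product of finite field extensions of $\Frac B$. Hence $Q$ is reduced, and each of its minimal primes is the kernel of the map to one of these fields. The derivations $\partial_i\otimes1+1\otimes\partial/\partial s_i$ act on $Q$ and $Q'$. They kill the idempotents of $Q'$, so they preserve the minimal primes of $Q$.

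By Taylor's formula, the surjection $\mu:Q\to B$ given by $f\otimes g\mapsto\theta(f)g$ intertwines these derivations with the $\partial/\partial s_i$. Let $\mfn=\mu^{-1}(\mfm_B)$, and let $\mfq\subseteq\mfn$ be a minimal prime. Then $\mu(\mfq)$ is a proper ideal of $k[[s]]$ preserved by all partial derivatives, so it is zero. The domain $Q/\mfq$ is algebraic over $B$, and its ideal $(\ker\mu)/\mfq$ meets $B$ in zero. Hence $\mfq=\ker\mu$. The reduced ring $Q_\mfn$ therefore has $(\ker\mu)Q_\mfn$ as its only minimal prime. It follows that $Q_\mfn\simeq B$, so $B$ is flat over $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We first treat a single arc $\gamma:\Spec V\to X$ of finite order. By the Cohen structure theorem, there is a local $k$-embedding $V\subseteq k'[[t]]$ with $k'$ an algebraically closed extension of $k$. After extending the ground field, we may assume that $V=k[[t]]$.

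Let $R_n\subseteq K$ be the local ring of the center of $\gamma$ on $X_n$, and let $R=\bigcup_nR_n$. The inclusions $R_n\subseteq R_{n+1}$ are local, so $R$ is a local ring with residue field $k$. For the normalized tower, $R$ is integrally closed. The lifts of $\gamma$ give a local homomorphism $R\to k[[t]]$. We write $\ord f\in\N\cup\{\infty\}$ for the order of the image of $f\in R$, so that $f$ is a unit exactly when $\ord f=0$.

By Lemma \ref{L:charts}, each $R_n$ contains a coordinate system $b^{(n)}$ such that $R_{n+1}$ is a localization of $R_n[\partial_{b^{(n)}}R_n]$ or of its normalization. In particular,
\begin{equation}\label{Eq:step}
\partial f/\partial b_i^{(n)}\in R_{n+1}\qquad\text{for all }f\in R_n.
\end{equation}

Apply Lemma \ref{L:flow} to an affine neighborhood of the center on $X$, taking for $\xi$ the image of the generic point of $\gamma$. We obtain $x$, $h$, and $\Phi$, with $\ord h<\infty$. By Lemma \ref{L:stable} and induction, every $R_n$ is stable under $\Phi$. Taking the coefficient of $s_i$ gives
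\begin{equation}\label{Eq:bound}
h^2\,\partial f/\partial x_i\in R\qquad\text{for all }f\in R.
\end{equation}
Set $b^{(-1)}=x$, and for $n\geq0$ define
$$j_n:=\det\left(\frac{\partial b^{(n-1)}}{\partial b^{(n)}}\right),\qquad u_n:=\det\left(h^2\,\frac{\partial b^{(n)}}{\partial x}\right).$$
Both matrices have entries in $R$, by \eqref{Eq:step} and \eqref{Eq:bound}. The chain rule gives $h^{2d}=j_0j_1\cdots j_n\,u_n$ for every $n$, and therefore
\begin{equation}\label{Eq:sum}
\sum_{n\geq0}\ord j_n\leq 2d\,\ord h<\infty.
\end{equation}
The terms are nonnegative integers, so there is an $n_0$ such that $j_n$ is a unit of $R$ for all $n>n_0$. Consequently, the $R$-module of derivations spanned by the $\partial/\partial b_i^{(n)}$ is the same for all $n\geq n_0$. By \eqref{Eq:step}, this module maps every $R_n$ into $R$.

Lemma \ref{L:smooth} now applies with $b=b^{(n_0)}$. It shows that $R$ is regular and is a localization of a finitely generated algebra. That algebra lies in some $R_n$, and then $R_n=R$ because the inclusion $R_n\subseteq R$ is local. Thus the center of $\gamma$ on $X_n$ is smooth.

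It remains to prove uniformity. Suppose that for every $n$ there is an arc $\gamma_n:\Spec V_n\to X$ of order at most $e$ whose center on $X_n$ is singular. Its center on $X_m$ is then singular for all $m\leq n$. Fix a nonprincipal ultrafilter on $\N$, and let $V^*$ be the ultraproduct of the $V_n$. This is a valuation ring containing $k$, and its maximal ideal is generated by the class $t$ of a sequence of uniformizers. Hence $V:=V^*/\bigcap_it^iV^*$ is a discrete valuation ring.

Fix $m$, and cover $X_m$ by finitely many affine open sets. One of them, say $\Spec A$, contains the lift of $\gamma_n$ for almost all $n$, in the sense of the ultrafilter. These lifts define a homomorphism $A\to V^*\to V$, and hence an arc $\gamma^{(m)}$ on $X_m$. This arc does not depend on the cover, and the $\gamma^{(m)}$ are compatible with the maps of the tower. The ideal of the singular locus of $X_m$ maps into $tV$, so the center of $\gamma^{(m)}$ is singular.

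On the other hand, one of finitely many local generators of $\Jac_X$ has valuation at most $e$ along almost all $\gamma_n$. Thus $\gamma^{(0)}$ has order at most $e$, while all of its lifts have singular centers. This contradicts the first part of the proof.
\end{proof}

The proof also shows how a tower can fail to terminate. Inequality \eqref{Eq:sum} holds equally for a real valuation of $K$ whose centers are closed points. If that valuation is never uniformized, then the series converges but has infinitely many nonzero terms.

\section{Nash towers in Grassmannians}\label{S:Grass}

In this section $k=\C$, and all towers are ordinary. Let $e_1,\ldots,e_{2m}$ be the standard basis of $\C^{2m}$, and let $E_i=\langle e_1,\ldots,e_i\rangle$. Define the {\bf staircase Schubert variety}
$$X(m):=\{V\in\Gr(m,2m)\mid\dim(V\cap E_{2l-1})\geq l-1\ \text{for}\ 1\leq l\leq m\}.$$
Its Grassmannian permutation begins $3,5,\ldots,2m-1,2m$. By \cite[Theorem 2.1]{RSW20}, the first Nash blow-up $X(m)_1$ is again a Schubert variety, so it is normal and Cohen--Macaulay. The higher levels behave very differently.

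\begin{theorem}\label{T:Schubert}
Let $Y$ be an affine toric variety of dimension $r$, not necessarily normal. For all sufficiently large $m$, the iterated Nash blow-up $X(m)_{r+3}$ has an open subset isomorphic to the product of $Y$ and a torus.
\end{theorem}

\begin{corollary}
For all sufficiently large $m$, no iterated Nash blow-up of $X(m)$ is smooth. Equivalently, $X(m)_\infty$ is not of finite type.
\end{corollary}

\begin{proof}
By \cite{CDLL26}, there is a singular affine toric fourfold $Y$ whose Nash blow-up has an open subset isomorphic to $Y$. Apply Theorem \ref{T:Schubert} to $Y$, and use that Nash blow-ups commute with open immersions and products.
\end{proof}

\subsection{Toric charts}

A {\bf semigroup} will mean a finitely generated submonoid $S$ of a lattice, and $\Z S$ denotes the lattice it generates. Let $B\subseteq S$ be a basis of $\Z S\otimes\Q$. We say that $b\in B$ {\bf occurs} in $a\in S$ if its coefficient $c_b$ in the expansion of $a$ is nonzero. Let $\partial_BS$ be the semigroup generated by $S$ and the differences $a-b$, where $a$ runs over generators of $S$ and $b$ occurs in $a$. We use two moves on semigroups.
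\begin{enumerate}
\item[(i)] Replace $S$ by $\partial_BS$.
\item[(ii)] Replace $S$ by its image in $\Z S/U$, where $U$ is a sublattice generated by elements of $S$ and $\Z S/U$ is torsion-free.
\end{enumerate}
Move (i) is the known description of the Nash blow-up of a toric variety; see \cite{GT14, CDLL26}.

\begin{lemma}\label{L:moves}
Suppose $S'$ is obtained from $S$ by a sequence of moves, exactly $n$ of which are of type (i). Then $(\Spec\C[S])_n$ has an open subset isomorphic to the product of $\Spec\C[S']$ and a torus.
\end{lemma}

\begin{proof}
It suffices to treat one move. In (i), the monomials $\chi^b$ with $b\in B$ form a coordinate system, and $\partial\chi^a/\partial\chi^b=c_b\chi^{a-b}$. Hence Lemma \ref{L:charts} applies. In (ii), the ring $\C[S+U]$ is a localization of $\C[S]$, and a splitting of $\Z S\to\Z S/U$ identifies $S+U$ with $S'\oplus U$.
\end{proof}

Define the {\bf ladder semigroup} $L_n$ as follows. Its lattice has basis $\rho_0,p_1,\ldots,p_n,q_1,\ldots,q_n$, and it is generated by this basis together with the elements
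$$\rho_i:=\rho_{i-1}+q_i-p_i,\qquad 1\leq i\leq n.$$
We now exhibit a toric chart of the Schubert variety $X(m)_1$.

\begin{lemma}\label{L:ladder}
If $m\geq n+3$, then $X(m)_1$ has an open subset isomorphic to the product of $\Spec\C[L_n]$ and a torus.
\end{lemma}

\begin{proof}
Consider the chart of $\Gr(m,2m)$ on which $V$ is spanned by the vectors $e_{2i-1}+\sum_jx_{ij}e_{2j}$. There, the conditions defining $X(m)$ say that each submatrix $(x_{ij})_{i\leq l\leq j}$ has rank at most one. The entries with $i>j$ are unconstrained. Where $x_{1m}\neq0$, the conditions are equivalent to $x_{ij}=x_{im}x_{1j}/x_{1m}$ for all $i\leq j$. Since $X(m)$ is irreducible, its intersection with the chart is the product of an affine space and $\Spec\C[F]$. Here $F$ is generated by the elements $f_{ij}=\alpha_i+\beta_j$ with $i\leq j$, for independent vectors $\alpha_i$ and $\beta_j$.

Take for $B$ the set of all $f_{ll}$ and $f_{l,l+1}$. The other generators have $j\geq i+2$ and expand as
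$$f_{ij}=\sum_{l=i}^{j-1}f_{l,l+1}-\sum_{l=i+1}^{j-1}f_{ll}.$$
Taking $j=i+2$ shows that $\partial_BF$ contains
$$\alpha'_i:=\alpha_i-\alpha_{i+1}\quad(1\leq i\leq m-2),\qquad\beta'_i:=\beta_{i+1}-\beta_i\quad(2\leq i\leq m-1).$$
Every difference $f_{ij}-b$, with $b$ occurring in $f_{ij}$, is a sum of these elements. Also, $f_{l,l+1}$ equals $\alpha'_l+f_{l+1,l+1}$ or $f_{ll}+\beta'_l$. Thus $\partial_BF$ is generated by the $\alpha'_i$, the $\beta'_i$, and the $f_{ll}$.

For $2\leq l\leq m-2$ we have $f_{l+1,l+1}=f_{ll}+\beta'_l-\alpha'_l$. Hence the $2m-1$ elements $f_{11},f_{22},f_{mm},\alpha'_i,\beta'_i$ form a basis of $\Z F$. Dividing out $f_{11},f_{mm},\alpha'_1,\beta'_{m-1}$ by move (ii) gives $L_{m-3}$. Dividing out $p_i$ and $q_i$ for $i>n$ then gives $L_n$.
\end{proof}

\subsection{Proof of Theorem \ref{T:Schubert}}

The idea is to record the generators of a given semigroup as partial sums along a ladder, using many independent copies of each basis vector. Successive Nash blow-ups then let us identify the copies, one basis vector at a time.

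\begin{proof}[Proof of Theorem \ref{T:Schubert}]
Write $Y=\Spec\C[T_0]$, and set $T=T_0\oplus\N$ and $d=r+1$. The semigroup $T$ contains a basis $u_1,\ldots,u_d$ of $\Z T$. Indeed, given a basis $a_1,\ldots,a_r$ of $\Z T_0$, choose $a\in T_0$ with $a+a_i\in T_0$ for all $i$, and take $(a,1)$ and the $(a+a_i,1)$. In the lattice $M=\Z u_0\oplus\Z T$, define a second basis by
$$z_d:=u_d,\qquad z_j:=u_j+2z_{j+1}\quad(0\leq j<d).$$
The {\bf degree} of an element of $M$ is its coefficient of $u_0$. Let
$$T^+:=T\oplus\N(u_0-z_1),$$
and choose generators $\tau_1,\ldots,\tau_g$ of $T^+$. One move of type (ii) takes $T^+$ to $T_0$. By Lemmas \ref{L:moves} and \ref{L:ladder}, it suffices to reach $T^+$ from some $L_n$ using exactly $d+1$ moves of type (i).

\smallskip
{\it Choosing the ladder.} Set
$$t_0:=z_0,\qquad t_1:=z_0-z_1,\qquad t_j:=u_0\quad(2\leq j\leq d),\qquad t:=t_0+\cdots+t_d.$$
Each $t_j$ lies in $u_0+T$. Choose a closed walk in $M$, with steps $\pm z_j$, that visits
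$$0,\quad t+\tau_1,\quad\ldots,\quad t+\tau_g,\quad0$$
in this order. Between two consecutive points of this list, we take all positive steps before all negative steps. By adding cancelling steps, we may assume that each $z_j$ is used at least three times. Write the steps as $\epsilon_iz_{c(i)}$ for $1\leq i\leq n$, with $\epsilon_i=\pm1$. Since the walk is closed, $\sum_{c(i)=j}\epsilon_i=0$ for every $j$.

Apply move (ii) to $L_n$, dividing out $\rho_0$, $\rho_n$, the $p_i$ with $\epsilon_i=1$, and the $q_i$ with $\epsilon_i=-1$. Let $y_i$ be the image of whichever of $p_i,q_i$ remains. We call $y_i$ a {\bf letter} of {\bf class} $c(i)$. The resulting lattice $M_0$ is generated by the letters, with the single relation $\sum_i\epsilon_iy_i=0$.

The image of $\rho_l$ is $\sum_{i\leq l}\epsilon_iy_i$. Let $\sigma_1,\ldots,\sigma_g$ be the partial sums corresponding to the chosen visits to $t+\tau_1,\ldots,t+\tau_g$. By our ordering of the steps, every other partial sum is obtained from $0$ or from some $\sigma_a$ by adding letters. Hence the resulting semigroup $S_0$ is generated by the letters and $\sigma_1,\ldots,\sigma_g$.

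\smallskip
{\it Identifying the letters.} For $1\leq j\leq d+1$, let $M_j$ be the quotient of $M_0$ in which, for each $l<j$, the letters of class $l$ are identified to a single element $z_l$. Its only relation is $\sum_{c(i)\geq j}\epsilon_iy_i=0$, so it is torsion-free, and $M_{d+1}=M$. We write $\pi:M_j\to M$ for the quotient map and use it to define degrees on $M_j$. For $l\leq j-2$, we regard $u_l=z_l-2z_{l+1}$ as an element of $M_j$. Define semigroups $C_j\subseteq M_j$ by
\begin{align*}
C_0&:=\langle y_1,\ldots,y_n\rangle,\\
C_j&:=\langle u_0,\ldots,u_{j-2}\rangle+\langle y_i,\ z_{j-1}-y_i\mid c(i)\geq j\rangle\qquad(1\leq j\leq d),\\
C_{d+1}&:=\langle u_0,\ldots,u_d\rangle.
\end{align*}

For $0\leq j\leq d$, choose three distinct letters $y,y',y''$ of class $j$. Let $B_j\subseteq C_j$ consist of $u_0,\ldots,u_{j-2}$, the element $z_{j-1}-y'$ if $j\geq1$, and all letters of class at least $j$ other than $y$. This is a basis of $M_j$. We claim that $\partial_{B_j}C_j$ contains generators of the kernel of $M_j\to M_{j+1}$, and that its image in $M_{j+1}$ is $C_{j+1}$.

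Every letter in $B_j$ occurs in $y$, so $\partial_{B_j}C_j$ contains $y-y_i$ whenever $c(i)\geq j$. The differences with $c(i)=j$ generate the kernel, and the others map to $z_j-y_i$. This proves the claim for $j=0$. For $j\geq1$, we must also expand
$$z_{j-1}-y_i=(z_{j-1}-y')+(y'-y_i).$$
These generators contribute the elements $y'-y_i$, which map to $0$ or to $z_j-y_i$. They also contribute certain elements $z_{j-1}-y_i-y_l$, where $y_l\in B_j$ is a letter. One of these is $z_{j-1}-y''-y'$, which maps to $u_{j-1}$. So the image contains all generators of $C_{j+1}$. Conversely, $z_j\in C_{j+1}$, and in $M_{j+1}$ we have
\begin{align*}
z_{j-1}-y_i-y_l&=u_{j-1}+(z_j-y_i)+(z_j-y_l),\\
z_{j-1}-y_i&=u_{j-1}+z_j+(z_j-y_i).
\end{align*}
So the image is contained in $C_{j+1}$, and the claim follows.

Define $S_{j+1}$ recursively as the image of $\partial_{B_j}S_j$ in $M_{j+1}$. By the claim and induction, $C_j\subseteq S_j$, and $S_{j+1}$ is obtained from $S_j$ by one move of each type. It remains to show that $S_{d+1}=T^+$.

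\smallskip
{\it Following the partial sums.} The semigroup $S_{d+1}$ is generated by $C_{d+1}$, which lies in $T^+$, and by the elements obtained from the $\sigma_a$ by subtracting at most one occurring element of $B_j$ at each step $j$. Each of the latter has the form
\begin{equation}\label{Eq:descendant}
\tau_a+\sum_{j=0}^d\bigl(t_j-\pi(b_j)\bigr),\qquad b_j\in B_j\cup\{0\}.
\end{equation}
Every element of $B_j$ has degree zero or one, and those of degree one map to $t_j$ under $\pi$. If $b_j$ has degree zero, then $\pi(b_j)$ is $0$ or is one of $z_l$, $u_l$, $z_l-z_{l+1}$ with $l\geq1$. In each case $z_1-\pi(b_j)\in T$. Since $t_j\in u_0+T$, it follows that
$$t_j-\pi(b_j)\in(u_0-z_1)+T.$$
Hence every element \eqref{Eq:descendant} lies in $T^+$, and $S_{d+1}\subseteq T^+$.

Finally, $\sigma_a$ has degree at least $d+1$, and some element of $B_j$ of degree one occurs in any element of $S_j$ of positive degree. We may therefore choose $b_j$ of degree one at each of the $d+1$ steps. With these choices, \eqref{Eq:descendant} equals $\tau_a$. Thus $S_{d+1}=T^+$.
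\end{proof}

The intermediate semigroups in this proof need not be saturated, so the argument does not apply to the normalized tower.

\begin{question}
Is there a Grassmannian Schubert variety whose normalized Nash tower never becomes smooth?
\end{question}

\end{document}
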